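\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Classicality outside the image of $\theta$]{Classicality for
overconvergent eigenforms outside the image of $\theta$ on Shimura
varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

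\begin{abstract}
For the compact PEL Shimura varieties of type C attached to quaternion
algebras, we show that the top rigid cohomology group of the ordinary locus
is a quotient of the de Rham cohomology at level $K_0(p)$. Hence an
overconvergent eigenform of any slope which is not in the image of $\theta$
has classical Hecke eigenvalues. We extend this to cusp forms on all Shimura
varieties of Hodge type that are quasi-split at $p$. The extension needs a
genericity condition on a Levi subgroup, which is empty when that subgroup
is a torus.
\end{abstract}

\maketitle

\section{Introduction}

Coleman \cite{Col} proved that an overconvergent eigenform of weight
$k\geq2$ and slope below $k-1$ is classical. Behind this lies a statement
with no slope in it. The cokernel of the operator $\theta^{k-1}$ from weight
$2-k$ to weight $k$ is a cohomology group of the ordinary locus, and only
classical systems of Hecke eigenvalues occur in this group. The slope bound
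serves to keep a form out of the image of $\theta^{k-1}$. Our subject is the
slope-free statement in higher dimension.

Johansson \cite{Joh} carried Coleman's method over to the following setting.
Let $F$ be a totally real field of degree $d$, and $B$ a totally indefinite
quaternion division algebra over $F$ which is split above $p$. Let $G^\star$
be the group of elements of $B^\times$ with rational reduced norm, and let
$X$ and $Y$ be its Shimura varieties of levels $K^pG^\star(\Z_p)$ and
$K^pK_0(p)$. For a weight $k=(k_\tau)$ with all $k_\tau\geq2$ there is an
operator $\theta$ with values in overconvergent forms of weight $k$, and
\[
\coker\theta=H^d_{rig}(X^{ord},V)
\]
for an automorphic coefficient system $V$. The main theorem of \cite{Joh}
says that an eigenform has classical eigenvalues if its $U_p$-slope is less
than both $\min_\tau(k_\tau-1)$ and
\[
\min_{\mathfrak p\mid p}\Big(\min\big(1/2,\,1/[F_{\mathfrak p}:\Q_p]\big)
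\sum_{\tau\mid\mathfrak p}(k_\tau-2)\Big).
\]
Johansson suggested the conjecture that lying outside the image of $\theta$
is enough, and proved it for $F=\Q$. He also raised the problem of treating
other Shimura varieties.

Small slopes are now well understood. Boxer and Pilloni \cite{BP} prove
classicality of small slope cusp forms on Shimura varieties of abelian type
that are quasi-split at $p$, and for $X$ this gives the bound
$\min_\tau(k_\tau-1)$. Less is known without a slope bound. Tian and Xiao
\cite{TX} proved the analogue of the conjecture for Hilbert cusp forms when
$p$ is unramified. Jiang \cite{Ji1,Ji2} extended Pan's de Rham criterion for
classicality \cite{Pan2} to Hilbert modular varieties. Along the way he
showed, for any $p$, that the rigid cohomology of the associated Igusa
varieties is classical for the spherical Hecke algebra away from $p$. Both
arguments describe the non-ordinary locus by means of other quaternionic
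Shimura varieties, and so are particular to forms of $\mathrm{GL}_2$.

We give an argument which needs no description of the non-ordinary locus. To
state its general outcome, let $G$ be the group of a Shimura datum of Hodge
type, with Shimura varieties $S_K$ of dimension $d$, compact or not. Assume
that $G_{\Q_p}$ is quasi-split. The eigenvalues at $p$ of a finite slope
eigenform make up a character $\chi$ of a maximal torus $T\subseteq G(\Q_p)$.
The Shimura datum singles out a Levi subgroup $M\supseteq T$, and we call
$\chi$ \emph{$M$-generic} if it occurs in the Jacquet module of no
non-generic irreducible representation of $M$. For Hilbert modular
varieties, for $X$, and for Picard modular surfaces at a non-split prime, we
have $M=T$ and every $\chi$ is $M$-generic. For Siegel modular varieties of
genus $g$ we have $M=\mathrm{GL}_g\times\mathrm{GL}_1$, and it suffices that
no two of the $g$ Satake parameters of $\chi$ on $\mathrm{GL}_g$ have
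ratio $p$.

\begin{thm*}
1) (Theorem \ref{thm:quat}) For all $F$, $B$, $p$ and $k$ as above, the
restriction map
\[
H^d_{dR}(Y,V)\longrightarrow H^d_{rig}(X^{ord},V)=\coker\theta
\]
is surjective. If $K^p$ contains the norm one group of $B_v$ for one place
$v$ where $B$ ramifies, then every overconvergent Hecke eigenform outside
the image of $\theta$ has the same eigenvalues, including that of $U_p$, as
a classical form of weight $k$ and level $K^pK_0(p)$.

2) (Theorem \ref{thm:general}) Let $G$ be of Hodge type and quasi-split at
$p$, and let $V$ be an irreducible algebraic representation of $G$. Let $f$
be an overconvergent cuspidal eigenform of finite slope, of level $K^pK$ and
of the weight attached to $V$. If $f$ is not in the image of $\theta$ and
its character $\chi$ is $M$-generic, then its system of eigenvalues, at $p$
and away from $p$, occurs in $H^d_c(S_K,V)$.
\end{thm*}

Part 1) proves Johansson's conjecture in the sense in which he proved it for
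$F=\Q$, namely for systems of eigenvalues. His tame level $K_1(c,N)$
satisfies the hypothesis as soon as $N$ is prime to one ramified place. What
part 1) adds to results of the type of \cite{Ji1} is the surjection. It
controls $U_p$, the level and the Hecke operators at bad primes, and it
shows that the Hecke algebra away from $p$ acts semisimply on
$\coker\theta$. There is no parity condition on $k$. For groups of higher
rank we know of no result like part 2) in the literature. Neither part
restricts the slope or the ramification at $p$, and no Galois
representations attached to eigenforms are used.

The paper is arranged as follows. Section \ref{sec:groups} introduces
characters $\psi_n$ of the principal congruence subgroups $K_n$ at $p$ which
approximate a Whittaker character. This device is due to Rodier \cite{Rod};
see also \cite{MW}. The same section collects what we need about the
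Hodge--Tate period map. Section \ref{sec:forms} defines overconvergent forms
as germs along the fibre of this map over a point $z_0$. The proofs are in
Section \ref{sec:coh}. There we show that on $\psi_n$-eigenfunctions,
$p^{2n}$ times the exterior derivative is asymptotically multiplication by a
fixed $1$-form. This form is a component of the geometric Sen operator,
which was computed by Pan \cite{Pan1} and Rodr\'iguez Camargo \cite{RC}, and
it vanishes only over $z_0$. As in the method of stationary phase, the
$\psi_n$-part of the cohomology of the whole Shimura variety is therefore
computed on an affinoid neighbourhood of one fibre. Runge approximation then
shows that germs along this fibre come from global classes.

We should say what is not proved. We obtain classical systems of
eigenvalues, and do not show that $f$ itself is classical. In part 2) we do
not claim that the global class is holomorphic or cuspidal. We expect part
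2) to hold for every $\chi$, but the characters $\psi_n$ do not detect
non-generic representations of $M$, and we have not been able to remove the
hypothesis when $M\neq T$.

\section{The groups and the Shimura varieties}\label{sec:groups}

Put $C=\mathbb C_p$ and fix an isomorphism $C\cong\mathbb C$. Rigid spaces
and smooth representations are over $C$. We fix compatible primitive roots
of unity $\zeta_{p^m}$ and let $\mathbf e$ be the character of $\Q_p/\Z_p$
with $\mathbf e(p^{-m})=\zeta_{p^m}$. Averaging over a compact group $J$ is
written $e_J$.

\subsection{Groups and characters}\label{sub:groups}

Let $G$ be the group of a Shimura datum of Hodge type, with $G_{\Q_p}$
quasi-split, and let $\mathfrak g=\Lie G_{\Q_p}$. Choose a Borel subgroup
$P_0=TN_0$ over $\Q_p$, with opposite unipotent radical $\bar N_0$. We use
the same letters for such subgroups and for their $\Q_p$-points.

Let $\cF$ be the Hodge--Tate flag variety. A point $z$ of $\cF$ is a
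parabolic subalgebra $\mathfrak p_z$, with nilradical $\mathfrak n_z$. There
is exactly one point $z_0$ with $\mathfrak p_{z_0}\supseteq\Lie P_0$. Its
stabilizer in $G(\Q_p)$ is a parabolic subgroup $P=MN$ with $M\supseteq T$.
Put $\bar N_M=M\cap\bar N_0$. A smooth representation $\sigma$ of $M$ is
\emph{generic} if its coinvariants $\sigma_{\bar N_M,\psi}$ are non-zero for
some non-degenerate character $\psi$ of $\bar N_M$.

\begin{defn}
A smooth character $\chi$ of $T$ is \emph{$M$-generic} if every irreducible
smooth representation $\sigma$ of $M$ for which $\chi$ occurs in the
unnormalized Jacquet module $\sigma_{M\cap N_0}$ is generic.
\end{defn}

This holds whenever the corresponding principal series of $M$ is
irreducible. In particular it always holds if $M=T$, and \cite{BZ} gives the
criterion for Siegel modular forms stated in the introduction.

Embed $G_{\Q_p}$ in $\mathrm{GL}_h$ by means of a Hodge embedding, in a
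basis in which the maximal split subtorus of $T$ is diagonal. Set
\[
K_n=G(\Q_p)\cap\big(1+p^nM_h(\Z_p)\big).
\]
Let $y:\mathfrak g\to\Q_p$ be a linear form which, over $\overline\Q_p$, is
non-zero on every negative simple root space and zero on $\Lie T$ and on all
other root spaces. Then $\psi(u)=\mathbf e(-y(\log u))$ is a non-degenerate
character of $\bar N_M$, and all non-degenerate characters arise in this
way.

Let $a\in T$ be the value at $p$ of the sum of the positive coroots, so that
$y\circ\mathrm{Ad}(a)=p^{-2}y$. After conjugating $\psi$ by a power of $a$
we may extend $y$ to $M_h(\Q_p)$ so that $y(M_h(\Z_p))\subseteq p\Z_p$. For
$n\geq2$ the formula
\[
\psi_n(k)=\mathbf e\big(-p^{-2n}y(k-1)\big)
=\mathbf e\big(-p^{-2n}y(\log k)\big)
\]
then defines a character of $K_n/K_{2n}$. A superscript $\psi_n$ denotes the
subspace on which $K_n$ acts through $\psi_n$.

\begin{lem}\label{lem:group}
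a) If $z\neq z_0$ is a point of $\cF$ with values in a field, then $y$ does
not vanish on $\mathfrak n_z$.

b) Let $Q$ be a smooth representation of $P$. Suppose that for all large $n$
it has no non-zero vector on which $K_n\cap P$ acts through $\psi_n$. Then
$Q_{\bar N_M,\psi}=0$.
\end{lem}

\begin{proof}
a) A non-degenerate invariant bilinear form identifies $y$ with a regular
nilpotent element $y^*\in\Lie N_0$, and the orthogonal complement of
$\mathfrak n_z$ is $\mathfrak p_z$. If $y^*\in\mathfrak p_z$, then $y^*$
lies in a Borel subalgebra of $\mathfrak p_z$. A regular nilpotent element
lies in only one Borel subalgebra, so $z=z_0$.

b) We have $K_n\cap P=(K_n\cap\bar N_M)(K_n\cap P_0)$. The character
$\psi_n$ is trivial on the second factor, and conjugation by $a$ maps this
factor into itself. On the first factor $\psi_n(u)=\psi(a^nua^{-n})$. Let
$v\in Q$. For large $n$ the group $K_n\cap P_0$ fixes $v$, hence also
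$a^{-n}v$. Project $a^{-n}v$ to the $\psi_n$-eigenspace of $K_n\cap P$ and
apply $a^n$. This gives
\[
0=\int_{K_n\cap\bar N_M}\psi(a^nua^{-n})^{-1}\,a^nua^{-n}v\;du ,
\]
and the integral has the same image as $v$ in $Q_{\bar N_M,\psi}$.
\end{proof}

\subsection{Shimura varieties and the period map}

Fix a neat tame level $K^p$. For $K\subseteq G(\Q_p)$ compact open, let
$S_K$ be the Shimura variety of level $K^pK$ as an adic space over $C$, let
$d$ be its dimension, and let $S^*_K$ be its minimal compactification. At
level $K_2$ fix a smooth projective toroidal compactification with normal
crossings boundary. Normalization gives $\varpi:S_K^{tor}\to S_K^*$ for all
$K\subseteq K_2$, with finite Kummer \'etale transition maps.

We write $S_\infty^*$ and $S_\infty^{tor}$ for the two towers. Groups act on
them on the left, and on functions by $gf=f\circ g^{-1}$. The Hodge--Tate
period map $\pi:S^*_\infty\to\cF$ is $G(\Q_p)$-equivariant and invariant
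under the Hecke correspondences away from $p$; see \cite{Sch3}, \cite{CS}
and \cite[\S4.4]{BP}.

A quasi-compact open $\BB\subseteq\cF$ has an open stabilizer. If $K$
stabilizes $\BB$, then $\pi^{-1}(\BB)$ is the preimage of a quasi-compact
open $W_K(\BB)\subseteq S^*_K$. We call $\BB$ \emph{good} if $W_K(\BB)$ is
affinoid. This does not depend on $K$, and it is preserved by translation
and by finite intersections. We will use two known facts.

\medskip
\noindent\textbf{(A)} \emph{The point $z_0$ has a basis of neighbourhoods
consisting of good closed polydiscs $\BB$ with the following property. If
$\BB'$ is a Weierstrass subdomain of $\BB$, then $W_K(\BB')$ is a
Weierstrass subdomain of $W_K(\BB)$ for all small $K$.}
\medskip

Indeed, by \cite[Theorem III.3.18]{Sch3} the standard affinoids of the
Siegel flag variety have preimages which come from affinoids at finite
level, and functions on these preimages are uniform limits of functions of
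finite level. One pulls back along the finite maps to the Siegel tower, and
replaces the functions defining $\BB$ and $\BB'$ by approximations of finite
level.

For the second fact, cover $S_{K_2}^{tor}$ by finitely many small affinoid
toric charts $U$, on which the vector bundles considered below are free. The
coordinates $T_1,\dots,T_d$ of such a chart are invertible off the boundary,
and the $d\log T_i$ are a basis of the logarithmic differentials. Let
$U_\infty$ be the preimage of $U$ in $S^{tor}_\infty$. Adjoining the roots
of the $T_i$ to $U_\infty$ gives a tower $\widetilde U$ over $U$ with group
$K_2\times\Gamma$. For $\gamma\in\Gamma$ define $\gamma_i\in\Z_p$ by
$T_i^{1/p^m}\circ\gamma=\zeta_{p^m}^{\gamma_i}T_i^{1/p^m}$. By a function on
$\widetilde U$ we mean a uniform limit of functions of finite level.

\medskip
\noindent\textbf{(B)} \emph{There are an invertible $h\times h$ matrix $\cP$
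of functions on $\widetilde U$ and matrices $\vartheta_i\in M_h(\cO(U))$
such that}
\begin{equation}\label{eq:sen}
\cP\circ(k,\gamma)=k\,\cP\,\Big(1-\sum_i\gamma_i\vartheta_i\Big),
\qquad (k,\gamma)\in K_2\times\Gamma .
\end{equation}
\emph{The matrices $\Theta_i=\cP\vartheta_i\cP^{-1}$ are $\Gamma$-invariant,
and at each point $x$ they form a basis of $\mathfrak n_{\pi(x)}$.}
\medskip

Formula \eqref{eq:sen} is the degree zero graded piece of the de Rham
comparison isomorphism \cite{Sch1,DLLZ} for the universal abelian scheme. Up
to sign, the $\vartheta_i$ are its Kodaira--Spencer matrices, so that
$\vartheta_i\vartheta_j=0$, and the $\Theta_i$ are the geometric Sen
operators. That they form a basis of $\mathfrak n_{\pi(x)}$ is
\cite[Theorem 1.1.4]{RC}.

\section{Automorphic forms and Hecke operators}\label{sec:forms}

\subsection{De Rham and dual BGG complexes}

Let $V$ be an irreducible algebraic representation of $G_C$, and let
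$(\mathcal V,\nabla)$ be the canonical extension to $S_K^{tor}$ of the
associated bundle with connection. Let $\mathcal I$ be the ideal of the
reduced boundary, and put
\[
\cD^\bullet=\mathcal V\otimes\Omega^\bullet(\log)\otimes\mathcal I .
\]

\noindent\textbf{(C)} \emph{If $\mathcal E$ is the canonical extension of an
automorphic vector bundle, then
$R^i\varpi_*(\mathcal E\otimes\mathcal I)=0$ for $i>0$. The complex
$\varpi_*\cD^\bullet$ does not depend on the toroidal compactification, so
it is defined for every $K$ and is Hecke-equivariant. Its hypercohomology is
$H^*_c(S_K,V)$.}
\medskip

The vanishing is proved in \cite{LSt} for PEL data and in \cite{Lan} in
general, and the rest is standard. If $S_K^{tor}$ is singular one passes to
a smooth refinement, which does not change the derived direct image. For
compact $S_K$ there is no boundary and $\varpi$ is the identity. We put
\[
\Pi=\varinjlim_KH^d_c(S_K,V).
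\]
This is an admissible representation of $G(\Q_p)$, with
$\Pi^K=H^d_c(S_K,V)$.

The dual BGG complex \cite{Fal,FC}, twisted by $\mathcal I$, is a filtered
quasi-isomorphic subcomplex of $\cD^\bullet$ whose terms have the form
$\mathcal E\otimes\mathcal I$. Its last term is
$\mathcal W\otimes\mathcal I$, where $\mathcal W$ is the smallest step of
the Hodge filtration of $\mathcal V$ tensored with $\Omega^d(\log)$. The
sections of $\mathcal W\otimes\mathcal I$ are the \emph{cusp forms of the
weight attached to $V$}, and $\theta$ denotes the last differential.

\subsection{Overconvergent automorphic forms}

If $K$ stabilizes $\BB$, let $\cA^\bullet(\BB,K)$ be the complex of sections
of $\varpi_*\cD^\bullet$ over $W_K(\BB)$. For good $\BB$ its terms are
Banach spaces. Put
\[
\cA^\bullet(\BB)=\varinjlim_K\cA^\bullet(\BB,K),\qquad
\cA^\bullet=\varinjlim_{\BB\ni z_0}\cA^\bullet(\BB).
\]
We give $\cA^j$ the locally convex inductive limit topology, using good
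$\BB$. It is a smooth representation of $P$ with a commuting action of the
Hecke algebra away from $p$.

\begin{defn}
An \emph{overconvergent cusp form} of the weight attached to $V$ is an
element of $\cA^d$ which comes from sections of
$\mathcal W\otimes\mathcal I$. We write $H=\cA^d/\nabla\cA^{d-1}$, and
$\overline H$ for the quotient of $\cA^d$ by the closure of
$\nabla\cA^{d-1}$.
\end{defn}

By (C), the terms of both complexes are acyclic over affinoids of $S_K^*$.
Hence $H$ is the cokernel of $\theta$ on overconvergent cusp forms, and we
have a restriction map
\[
\res:\Pi\longrightarrow H
\]
which commutes with $P$ and with the Hecke operators away from $p$. The next
lemma shows that the invariants under $K\cap P$ are the sections on $S^*_K$
defined near the image of $\pi^{-1}(z_0)$. These are the overconvergent
forms of level $K$ in the usual sense.

\begin{lem}\label{lem:ind}
Let $\xi$ be a smooth character of a compact open subgroup $K$, and let
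$K\cap P$ act on $\omega\in\cA^j$ through $\xi$. Then $\omega$ extends to an
element of $\cA^j(\BB')$ on which $K$ acts through $\xi$, for some
$K$-stable neighbourhood $\BB'$ of $Kz_0$. Two such extensions agree on a
smaller neighbourhood of $Kz_0$.
\end{lem}

\begin{proof}
Represent $\omega$ at a level $K'\subseteq\ker\xi$ which is normal in $K$.
Then $\omega$ is defined over a neighbourhood of $K'z_0$. For $k\in K\cap P$
the identity $k\omega=\xi(k)\omega$ holds over a neighbourhood of $z_0$.
Both sides are $K'$-invariant, so it holds over a neighbourhood of $K'z_0$.
Now $Kz_0$ is the union of the finitely many compact sets $kK'z_0$ with
$k\in K/(K\cap P)K'$, and these have disjoint neighbourhoods. Over the
neighbourhood of $kK'z_0$ take the section $\xi(k)^{-1}k\omega$, and shrink.
Uniqueness follows from equivariance.
\end{proof}

\subsection{Hecke operators at $p$}\label{sub:hecke}

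Let $K=(K\cap N_0)(K\cap T)(K\cap\bar N_0)$ be a compact open subgroup with
an Iwahori decomposition. Let $T^+$ be the monoid of those $t\in T$ with
$t(K\cap N_0)t^{-1}\subseteq K$ and $t^{-1}(K\cap\bar N_0)t\subseteq K$. It
generates $T$. It contains \emph{strictly dominant} elements, meaning that
$|\alpha(t)|<1$ for all positive roots $\alpha$.

On the $(K\cap P_0)$-invariants of a smooth representation of $P_0$, the
monoid $T^+$ acts by $U_t=e_{K\cap N_0}\,t$. On $\Pi^K$ this is a non-zero
multiple of the Hecke operator $[KtK]$. A \emph{finite slope eigenform} of
level $K^pK$ is an overconvergent cusp form $f\neq0$, fixed by $K\cap P_0$,
such that $U_tf=\chi(t)f$ for a character $\chi:T\to C^\times$. We also ask
that $f$ be an eigenvector for a fixed commutative algebra $\mathcal H^p$ of
Hecke operators away from $p$.

Let $t\in T^+$ be strictly dominant. We recall two observations of Jacquet.
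\begin{enumerate}
\item[(J1)] If $c\in\Pi^{K\cap P_0}$, then $U_t^jc=e_Kt^jc\in\Pi^K$ for
large $j$, because $t^jc$ is then fixed by $K\cap\bar N_0$.
\item[(J2)] An eigenvector of $U_t$ with non-zero eigenvalue has non-zero
image in the $N_0$-coinvariants, because
$U_t^j=t^je_{t^{-j}(K\cap N_0)t^j}$ and the groups $t^{-j}(K\cap N_0)t^j$
exhaust $N_0$.
\end{enumerate}
The following lemma says that nothing of finite slope is lost in passing
from $H$ to $\overline H$.

\begin{lem}\label{lem:sep}
Let $t\in T^+$ be strictly dominant and $\alpha\in C^\times$. Then
$U_t-\alpha$ is injective on the kernel of $H^{K\cap P_0}\to\overline H$.
\end{lem}

\begin{proof}
The open Bruhat cell centred at $z_0$ is an affine space on which $t$ is
expanding. Inside it choose good $(K\cap P_0)$-stable neighbourhoods $\BB$
and $\BB^+$ of $z_0$, with the closure of $\BB$ contained in $\BB^+$.
Replacing $K$ by $K\cap t^{-i}Kt^i$, which does not change $K\cap P_0$, we
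may assume that $K$ stabilizes both. Replacing $t$ and $\alpha$ by powers,
we may assume that $t\BB\supseteq\BB^+$.

Then $U=e_Kt$ acts on $E^\bullet=\cA^\bullet(\BB,K)$ and factors through the
restriction from $\cA^\bullet(\BB^+,K)$, so it is compact. Let $e_\alpha$ be
the Riesz projector onto the generalized $\alpha$-eigenspace
$E^\bullet_\alpha$, which is a finite-dimensional subcomplex.

Let $\omega\in\cA^\bullet(\BB',K')$ with $z_0\in\BB'$. For $j$ large in
terms of $\BB'$ and $K'$, the section $t^j\omega$ is defined over $\BB$ and
fixed by $K\cap\bar N_0$. So $s_j\omega=e_Kt^j\omega$ lies in $E^\bullet$,
and $s_{j+1}\omega=Us_j\omega$. Hence $U^{-j}e_\alpha s_j$ is independent of
large $j$, and defines a continuous map of complexes
$\cA^\bullet\to E_\alpha^\bullet$.

Now let $\omega\in\cA^d$ be fixed by $K\cap P_0$ and lie in the closure of
the exact forms, and suppose that $(U_t-\alpha)\omega$ is exact. Take $j$
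large. By continuity, $e_\alpha s_j\omega$ is exact in $E_\alpha^\bullet$.
Moreover $(U-\alpha)s_j\omega$ is exact in $E^\bullet$, and $U-\alpha$ is
invertible on $(1-e_\alpha)E^\bullet$, so $(1-e_\alpha)s_j\omega$ is exact.
Therefore $s_j\omega$ is exact. Its germ is $U_t^j\omega$, whose class in
$H$ is $\alpha^j$ times that of $\omega$.
\end{proof}

\section{Overconvergent de Rham cohomology}\label{sec:coh}

\subsection{Derivatives of $\psi_n$-eigenfunctions}

In this subsection $\|\cdot\|$ is the supremum norm, and all radii lie in
$|C^\times|$. Let $\DD(r)$ be the closed disc of radius $r$ with coordinate
$u$. Let $\widetilde\DD(r)$ be its universal pro-finite-\'etale cover,
pointed over $0$, with group $\Delta(r)$. A unit $g$ on $\DD(r)$ has a
Kummer character $\kappa_g:\Delta(r)\to\Z_p$, given by
$g^{1/p^m}\circ\delta=\zeta_{p^m}^{\kappa_g(\delta)}g^{1/p^m}$. The disc has
trivial Picard group, so every continuous homomorphism $\Delta(r)\to\Z/p^n$
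is the reduction of some $\kappa_g$.

\begin{lem}\label{lem:disc}
Let $g_j$ be finitely many units on $\DD(r)$, let $a_j\in C$, and let $R$ be
a uniform limit of functions of finite level on $\widetilde\DD(r)$. Suppose
that
\[
\Big\|\sum_ja_j\kappa_{g_j}(\delta)-(R\circ\delta-R)\Big\|\leq\eta
\quad\text{for all }\delta\in\Delta(r).
\]
Then $r\,\|\sum_ja_jg_j'/g_j\|\leq\eta$.
\end{lem}

\begin{proof}
Rescale so that $r=1$, and restrict to the circle $\mathbb T=\{|u|=1\}$.
This does not change the norm of a function on the disc. The pro-\'etale
cohomology group $H^1(\mathbb T,\widehat\cO)$ is free over $\cO(\mathbb T)$
on the class $\kappa_u$, and the image of $H^1(\mathbb T,\widehat\cO^+)$ in
it is $\cO^+(\mathbb T)\kappa_u$ \cite[Lemmas 5.5 and 5.6]{Sch1}. The class
of $\kappa_g$ is $(ug'/g)\kappa_u$ \cite[Lemma 3.24]{Sch2}. By assumption
the class $(\sum_ja_jug_j'/g_j)\kappa_u$ is represented by a cocycle of norm
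at most $\eta$, and the lemma follows.
\end{proof}

Let $U$ be an affinoid open of some $S^{tor}_{K_m}$ lying over one of our
charts. We write $U_n$ (for $n\geq m$), $U_\infty$ and $\widetilde U$ for
its preimages. A logarithmic vector field $\partial$ on $U$ lifts uniquely
to each finite level of $\widetilde U$. Define
\[
\lambda_\partial=\sum_iy(\Theta_i)\,\frac{\partial T_i}{T_i}.
\]

\begin{prop}\label{prop:symbol}
There is a sequence $\epsilon_n\to0$ such that
\[
\|p^{2n}\partial f-\lambda_\partial f\|\leq\epsilon_n\|f\|
\]
for all large $n$ and all $f\in\cO(U_{2n})^{\psi_n}$.
\end{prop}

\begin{proof}
It is enough to prove the bound at each $C$-point $x$ of $\widetilde U$ off
the boundary. All constants and radii below are independent of $x$.

\emph{Step 1: restriction to a disc.} The derivation $\partial$ is bounded
on $\cO(U)$. So for small $r$ the formula
\[
f\circ\phi=\sum_j\partial^jf(x)\,u^j/j!
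\]
defines a map $\phi:\DD(r)\to U$, with
$(f\circ\phi)'=(\partial f)\circ\phi$. The function
$\tau_i=(T_i\circ\phi)/T_i(x)$ has logarithmic derivative
$(\partial T_i/T_i)\circ\phi$. For small $r$ it is therefore the exponential
of a function of norm $O(r)$. It follows that $\phi$ avoids the boundary,
and that $\kappa_i=\kappa_{\tau_i}$ satisfies $|\kappa_i|=O(r)$.

Lift $\phi$ to $\tilde\phi:\widetilde\DD(r)\to\widetilde U$, sending the
base point to $x$. Then
\[
\tilde\phi\circ\delta=(\rho(\delta),\gamma(\delta))\circ\tilde\phi
\]
for a homomorphism $(\rho,\gamma):\Delta(r)\to K_m\times\Gamma$, and
$\gamma(\delta)_i=\kappa_i(\delta)$. Define matrices $R$ and $\Xi_i$ by
\[
1+R=(\cP\circ\tilde\phi)\,\cP(x)^{-1},\qquad
\Xi_i=\cP(x)\,(\vartheta_i\circ\phi)\,\cP(x)^{-1}.
\]
Then \eqref{eq:sen} becomes
\begin{equation}\label{eq:cocycle}
1+R\circ\delta=\rho(\delta)\,(1+R)\Big(1-\sum_i\kappa_i(\delta)\Xi_i\Big).
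\end{equation}
At any fixed finite level of $\widetilde U$ the derivation $\partial$ is
still bounded. So for $r$ small enough, the projection of $\tilde\phi$ to
that level factors through $\DD(r)$ and is given by the same Taylor series.
Since $\cP$ is a uniform limit of matrices of finite level, there is a
non-decreasing function $\epsilon(r)$, tending to $0$ with $r$, such that
\[
|\rho(\delta)-1|,\quad\|R\|,\quad\|\Xi_i-\Theta_i(x)\|\ \leq\ \epsilon(r).
\]
Fix $c\geq1$ bounding $\|\Xi_i\|$, $\|\tau_i'/\tau_i\|$ and $|\kappa_i|/r$
for all small $r$.

\emph{Step 2: Kummer theory.} Call $(n,r)$ \emph{admissible} if $n\geq3$,
$r\leq c^{-2}|p|^{n+3}$, $\epsilon(r)\leq|p|^3$, and
$\rho(\Delta(r))\subseteq K_n$ for every $x$. Assume this, and put
$\eta=\max(\epsilon(r),|p|^n)$. Both $\rho(\delta)-1$ and
$\kappa_i(\delta)\Xi_i$ have norm at most $|p|^n$, so expanding
\eqref{eq:cocycle} gives
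\begin{equation}\label{eq:linear}
\Big\|\rho(\delta)-1-\sum_i\kappa_i(\delta)\Theta_i(x)
-(R\circ\delta-R)\Big\|\leq|p|^n\eta .
\end{equation}
Let $\ell:M_h(\Z_p)\to\Z_p$ be any linear form. The map
$\delta\mapsto p^{-n}\ell(\rho(\delta)-1)$ is a homomorphism modulo $p^n$.
It is therefore congruent modulo $p^n$ to $\kappa_g$, for a unit $g$ on
$\DD(r)$ with $g(0)=1$. Apply $p^{-n}\ell$ to \eqref{eq:linear} and use
Lemma \ref{lem:disc}. We obtain
\begin{equation}\label{eq:dlog}
r\,\Big\|\frac{g'}{g}-p^{-n}\sum_i\ell(\Theta_i(x))\frac{\tau_i'}{\tau_i}
\Big\|\leq\eta .
\end{equation}

\emph{Step 3: the size of the disc.} Since $\eta\leq|p|^3$ and
$r|p|^{-n}c^2\leq|p|^3$, inequality \eqref{eq:dlog} gives
$r\|g'/g\|\leq|p|^3$. Integrating term by term, we see that on $\DD(|p|r)$
the unit $g$ is the exponential of a function of norm at most $|p|^4$. In
particular it is a $p$-th power there. Taking for $\ell$ each matrix entry
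in turn, we get $\rho(\Delta(|p|r))\subseteq K_{n+1}$. So $(n+1,|p|r)$ is
again admissible. As $(3,r)$ is admissible for small $r$, there is $b>0$
such that $(n,b|p|^n)$ is admissible for every $n\geq3$.

\emph{Step 4: the estimate.} Take $r=b|p|^n$ and $\ell=y$, and let
$f\in\cO(U_{2n})^{\psi_n}$. For $k\in K_n$ we have
$f\circ k=\mathbf e(p^{-2n}y(k-1))f$. So $f\circ\tilde\phi$ transforms under
$\Delta(r)$ in the same way as the root $g^{1/p^n}$ which equals $1$ at the
base point. Hence $f\circ\tilde\phi=g^{1/p^n}f_0$ with $f_0\in\cO(\DD(r))$,
and $\|f_0\|\leq\|f\|$ because $|g|=1$ everywhere. Differentiating at the
base point gives
\[
\partial f(x)=p^{-n}g'(0)f(x)+f_0'(0),\qquad |f_0'(0)|\leq\|f\|/r .
\]
By \eqref{eq:dlog} we have $|p^ng'(0)-\lambda_\partial(x)|\leq\eta/b$.
Therefore
\[
|p^{2n}\partial f(x)-\lambda_\partial(x)f(x)|
\leq b^{-1}\max\big(\epsilon(b|p|^n),|p|^n\big)\,\|f\| .\qedhere
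\]
\end{proof}

\subsection{Excision and the restriction map}

\begin{prop}\label{prop:excision}
Let $\BB$ be a good neighbourhood of $z_0$. For all large $n$ the group
$K_n$ stabilizes $\BB$, and restriction is an isomorphism
\[
\Pi^{\psi_n}\xrightarrow{\ \sim\ }H^d\big(\cA^\bullet(\BB)^{\psi_n}\big).
\]
\end{prop}

\begin{proof}
Let $x$ be a point of $S^{tor}_\infty$ with $\pi(x)\notin\BB$. By (B) and
Lemma \ref{lem:group} a), some $y(\Theta_i)$ is non-zero at $x$. This
function is $\Gamma$-invariant. By the theorem of Ax \cite{Ax}, its value at
$x$ lies in the completion of the union of the residue fields of the images
of $x$ in the $S_{K_n}^{tor}$. So there is a function $f_x$ of finite level,
defined near $x$, with $|f_x\,y(\Theta_i)-1|\leq|p|$ at $x$. This is an open
condition. Thus $\partial=f_xT_i\,\partial/\partial T_i$ satisfies
$\|\lambda_\partial-1\|\leq|p|$ over an affinoid neighbourhood of the image
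of $x$ at some finite level.

The complement of $\pi^{-1}(\BB)$ is quasi-compact. For some $m$ we can
therefore write $S^{tor}_{K_m}=W\cup Z$, where $W=\varpi^{-1}W_{K_m}(\BB)$
and $Z$ is a finite union of affinoids, each with a logarithmic vector field
$\partial$ such that $\|\lambda_\partial-1\|\leq|p|$.

Let $U$ be an affinoid open in one of them. We claim that
$\cD^\bullet(U_{2n})^{\psi_n}$ is acyclic for large $n$. Fix bases of the
bundles $\mathcal V\otimes\Omega^j(\log)$ on $U$. Each term of the complex
is then a space of tuples of $\psi_n$-eigenfunctions vanishing on the
boundary, and is complete for the supremum norm. Let $\iota_\partial$ be
contraction with $\partial$. The operator
$L=\nabla\iota_\partial+\iota_\partial\nabla$ acts on such tuples as
$\partial$ plus a matrix over $\cO(U)$ which does not depend on $n$. By
Proposition \ref{prop:symbol}, $p^{2n}L-1$ has norm less than $1$ for large
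$n$. So $L$ is bijective. It is also homotopic to zero, which proves the
claim.

Both $Z$ and $Z\cap W$ have finite covers by such affinoids $U$, and finite
intersections of these are of the same kind. So for large $n$ the
$\psi_n$-part of the hypercohomology of $\cD^\bullet$ vanishes on the
preimages of $Z$ and $Z\cap W$ at level $K_{2n}$. By the Mayer--Vietoris
sequence, $\Pi^{\psi_n}$ is the $\psi_n$-part of the hypercohomology in
degree $d$ of the preimage of $W$. By (C), and since $\BB$ is good, this is
computed by $\cA^\bullet(\BB)^{\psi_n}$.
\end{proof}

\begin{thm}\label{thm:res}
The cokernel $Q$ of $\Pi\to\overline H$ satisfies $Q_{\bar N_M,\psi}=0$ for
every non-degenerate character $\psi$ of $\bar N_M$. If $M=T$, then $Q=0$,
and every element of $\overline H$ is in the image of $\Pi^{\psi_n}$ for all
large $n$.
\end{thm}

\begin{proof}
Choose $y$ for $\psi$ as in Section \ref{sub:groups}. Fix a polydisc $\BB$
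as in (A), identified with the unit polydisc, and take $n$ so large that
Proposition \ref{prop:excision} applies. We show that every
$v\in\overline H$ on which $K_n\cap P$ acts through $\psi_n$ is in the image
of $\Pi^{\psi_n}$.

Lift $v$ to $\omega\in\cA^d$ with the same property. By Lemma \ref{lem:ind},
$\omega$ extends to an element of $\cA^d(\BB')^{\psi_n}$ for a neighbourhood
$\BB'\subseteq\BB$ of the compact set $K_nz_0$. We may take for $\BB'$ the
union of the closed polydiscs of one small radius around the points of
$K_nz_0$. This is a finite union. It is $K_n$-stable because automorphisms
of $\BB$ are isometries.

The projection $D_i$ of $\BB'$ to the $i$-th coordinate is a finite disjoint
union of closed discs. By Runge's theorem in one variable, polynomials are
dense in $\cO(D_i)$. They are then dense in $\cO(\prod_iD_i)$, and so in its
direct factor $\cO(\BB')$. Hence $\BB'$ is a Weierstrass subdomain of $\BB$
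\cite[\S7.3.4]{BGR}.

By (A), the map $\cA^d(\BB,K')\to\cA^d(\BB',K')$ has dense image for every
small open normal subgroup $K'$ of $K_n$. The same is true of its
$\psi_n$-part. So $\omega$ is a limit in $\cA^d$ of elements of
$\cA^d(\BB)^{\psi_n}$. These are of top degree, hence closed. By Proposition
\ref{prop:excision} their classes lie in the image of $\Pi^{\psi_n}$. This
image is finite-dimensional, hence closed in the Hausdorff space
$\overline H$, and so it contains $v$.

It follows that $Q$ satisfies the hypothesis of Lemma \ref{lem:group} b),
which gives the first assertion. If $M=T$ then $P=P_0$, and $\psi_n$ is
trivial on $K_n\cap P$. Any $v\in\overline H$ is fixed by $K_n\cap P$ for
large $n$, which gives the second.
\end{proof}

\subsection{Classicality, the case of Hodge type}

Let $K$ be as in Section \ref{sub:hecke}.

\begin{thm}\label{thm:general}
Let $\chi$ be an $M$-generic character of $T$.

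a) Let $H'\subseteq H^{K\cap P_0}$ be a finite-dimensional $T^+$-stable
subspace on which $\chi$ is the only eigencharacter. Then $H'$ is contained
in $\res\big(H^d_c(S_K,V)\big)$.

b) Let $f$ be a finite slope eigenform of level $K^pK$ and character $\chi$
which is not in the image of $\theta$. Then its system of eigenvalues for
$\mathcal H^p$ and the $U_t$ occurs in $H^d_c(S_K,V)$.
\end{thm}

\begin{proof}
a) We first show that $H'$ maps to zero in $Q$. Otherwise its image contains
a vector $w\neq0$ with $U_tw=\chi(t)w$ for all $t\in T^+$. Let
$Q'\subseteq Q$ be the $P$-subrepresentation generated by $w$. By (J2) the
representation $Q'_N$ of $M$ is non-zero. It is cyclic, so it has an
irreducible quotient $\sigma$, in which the image of $w$ is non-zero. By
(J2) again, $w$ has non-zero image in $\sigma_{M\cap N_0}$, and $T$ acts on
this image through $\chi$. So $\sigma$ is generic. But $\sigma$ is a
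subquotient of $Q$, and taking $(\bar N_M,\psi)$-coinvariants is exact. This
contradicts Theorem \ref{thm:res}.

Let $v\in H'$. We have shown that $v-\res c$ maps to zero in $\overline H$
for some $c\in\Pi$. After averaging, $c$ is fixed by $K\cap P_0$. Let
$t\in T^+$ be strictly dominant and put $\alpha=\chi(t)$. By (J1), and since
$\alpha\neq0$ and $\Pi^K$ is finite-dimensional, there is a polynomial
$\Phi$ such that $\Phi(U_t)v=v$ and $c'=\Phi(U_t)c$ lies in the generalized
$\alpha$-eigenspace of $\Pi^K$. Then $v-\res c'$ maps to zero in
$\overline H$ and is killed by a power of $U_t-\alpha$. By Lemma
\ref{lem:sep} it is zero.

b) The class of $f$ in $H$ is non-zero. By a) it is an eigenvector in a
quotient of the finite-dimensional Hecke module $H^d_c(S_K,V)$. So its
system of eigenvalues occurs in that module.
\end{proof}

\subsection{Classicality, the quaternionic case}

We now take $G=G^\star$, with $X$, $Y$, $k$ and $V$ as in the introduction,
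and $K=K_0(p)$. Here $\cF=(\mathbb P^1)^d$, the group $P=P_0$ consists of
the upper triangular matrices, and $M=T$. We have
$K\cap P_0=G(\Z_p)\cap P_0$ and $G(\Z_p)z_0=\cF(\Q_p)$.

The set $\pi^{-1}(\cF(\Q_p))$ is the closure of the ordinary locus
\cite[\S III.3]{Sch3}, and the neighbourhoods of this closure in $X$ are the
strict neighbourhoods of the ordinary locus. Lemma \ref{lem:ind}, applied to
$G(\Z_p)$, therefore identifies the overconvergent forms of \cite{Joh} with
our forms fixed by $K\cap P_0$. It also gives
\[
H^{K\cap P_0}=H^d_{rig}(X^{ord},V)=\coker\theta ,
\]
where $\theta$ now has the meaning it has in \cite{Joh}. On
$\Pi^K=H^d_{dR}(Y,V)$ the map $\res$ is pullback along the section of
$Y\to X$ given by the canonical subgroup. Up to normalizing constants, $U_p$
and $\langle p\rangle$ are operators $U_t$, with $t$ strictly dominant in
the first case and central in the second. By \cite[\S4.1 and \S4.4]{Joh},
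$\coker\theta$ is finite-dimensional and $U_p$ is invertible on it. Put
$\mathcal H=\mathcal H^p[U_p,\langle p\rangle]$.

\begin{thm}\label{thm:quat}
a) The map $\res:H^d_{dR}(Y,V)\to\coker\theta$ is surjective. It remains so
on the part of $H^d_{dR}(Y,V)$ contributed by infinite-dimensional
automorphic representations. In particular $\coker\theta$ is a semisimple
module for the full Hecke algebra away from $p$.

b) Suppose that $K^p$ contains the group $B_v^1$ of elements of reduced norm
one, for some place $v$ where $B$ ramifies. Let $f$ be an overconvergent
$\mathcal H$-eigenform of weight $k$ which is not in the image of $\theta$.
Then there is a classical eigenform of weight $k$ and level $K^pK_0(p)$ with
the same eigenvalues.
\end{thm}

\begin{proof}
a) By Matsushima's formula $\Pi=\Pi'\oplus\Pi''$, where $\Pi'$ comes from
infinite-dimensional automorphic representations and $\Pi''$ from
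characters. Both are semisimple for the Hecke algebra away from $p$. The
group $\bar N_0$ acts trivially on $\Pi''$, whereas $\psi_n$ is non-trivial
on $K_n\cap\bar N_0$ for large $n$. So $\Pi^{\psi_n}\subseteq\Pi'$, and
$\Pi'\to\overline H$ is surjective by Theorem \ref{thm:res}.

The kernel of $\coker\theta\to\overline H$ is finite-dimensional and $U_p$
is invertible on it, so it is zero by Lemma \ref{lem:sep}. Averaging over
$K\cap P_0$, we see that $(\Pi')^{K\cap P_0}\to\coker\theta$ is surjective.
Lift a basis of $\coker\theta$ and apply a large power of $U_p$. By (J1)
this produces elements of $(\Pi')^K$, and their images still form a basis.

b) By a), the eigenvalues of $f$ occur in the $K^pK$-invariants of the
finite part $\sigma_f$ of an infinite-dimensional automorphic representation
$\sigma$ of $G(\A)$ which contributes to $H^d_{dR}(Y,V)$. By strong
approximation, no factor $\mathrm{SL}_2(\mathbb R)$ acts trivially on
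$\sigma_\infty$. So $\sigma_\infty$ belongs to the discrete series packet of
weight $k$. We must show that $\sigma_\infty^{hol}\otimes\sigma_f$ is
automorphic, where $\sigma_\infty^{hol}$ is the holomorphic member of this
packet. This is an instance of the stability results of \cite{LL}, and we
include the argument.

After twisting we may assume that $\sigma$ is unitary. It occurs in the
restriction of a unitary automorphic representation $\tilde\sigma$ of
$(B\otimes\A)^\times$ \cite{LS}. The component $\tilde\sigma_v$ has a vector
fixed by the normal subgroup $B_v^1$, so it is a character. The
Jacquet--Langlands transfer of $\tilde\sigma$ is thus special at $v$, and so
it is not dihedral. Hence $\tilde\sigma$ is not isomorphic to its twist by
any non-trivial Hecke character \cite{LL}.

For a non-zero automorphic form $\varphi\in\tilde\sigma$ consider
\[
I(g)=\int_{G^{der}(\Q)\backslash G^{der}(\A)}|\varphi(g'g)|^2\,dg' .
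\]
Through the reduced norm this is a continuous function on the compact group
$\A_F^\times/F^\times(\A_F^\times)^2$. Its Fourier coefficient at a
character $\xi\neq1$ is the inner product of $\varphi$ with its twist by
$\xi$, which is zero. So $I$ is a positive constant, and $\varphi$ does not
vanish identically on $G(\A)$. Restriction of functions to $G(\A)$ is
therefore injective on $\tilde\sigma$, and every irreducible constituent of
$\tilde\sigma|_{G(\A)}$ is automorphic. One of these constituents is
$\sigma_\infty^{hol}\otimes\sigma_f$.
\end{proof}

\end{document}
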